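\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\p{\partial}
\def\bu{\mathbf{u}}
\def\bff{\mathbf{f}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\les{\lesssim}
\numberwithin{equation}{section}

\begin{document}

\title[A Sharp Criterion for the Prandtl Expansion]{A Sharp Criterion for the Validity of the Two-dimensional Prandtl Expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a monotone Prandtl layer describes the two-dimensional Navier--Stokes flow uniformly, vorticity and skin friction included, for as long as the vertical velocity near the wall stays a power of the viscosity below $\nu^{1/3}$. No analyticity or spectral stability is assumed. The exponent $1/3$ is optimal.
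\end{abstract}

\maketitle

\section{Introduction and Main Results}

We study the vanishing viscosity limit of the Navier--Stokes equations
\begin{equation}\label{NS}
\begin{cases}
\p_t\bu^\nu+\bu^\nu\cdot\nabla\bu^\nu+\nabla p^\nu=\nu\Delta\bu^\nu+\bff^\nu,\\
\nabla\cdot\bu^\nu=0,\qquad \bu^\nu|_{z=0}=0,\qquad \bu^\nu|_{t=0}=\bu^\nu_0 .
\end{cases}
\end{equation}
Here $(x,z)\in\cO=\T\times\R_+$, the velocity is $\bu^\nu=(u^\nu,v^\nu)$, and the vorticity is $\omega^\nu=\p_zu^\nu-\p_xv^\nu$. The force is small and may be zero. Let $\bu^E=(u^E,v^E)$ be an Euler flow on $[0,T]$, tangent to the wall, with pressure $p^E$ and vorticity $\omega^E$. We assume that it differs from a constant by an element of $C^\infty([0,T];H^\infty(\cO))$, and write $U>0$ and $P$ for the traces of $u^E$ and $p^E$ on the wall. With $\eps=\sqrt\nu$ and $y=z/\eps$, Prandtl's theory predicts that $u^\nu\approx u^E+u^P-U$, where
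\begin{equation}\label{Pr}
\begin{cases}
\p_tu^P+u^P\p_xu^P+v^P\p_yu^P+\p_xP=\p_y^2u^P,\\
\p_xu^P+\p_yv^P=0,\qquad (u^P,v^P)|_{y=0}=0,\qquad \lim_{y\to\infty}u^P=U .
\end{cases}
\end{equation}

When $\Omega=\p_yu^P$ is positive, the system \eqref{Pr} is well understood. Local solutions were obtained by Oleinik \cite{OS}, and by energy methods in \cite{AWXY,MW}. For global solutions see \cite{XZ,JLY}. Whether these solutions describe \eqref{NS} is a different matter. The expansion has been justified for analytic data \cite{SC,KNVW}, for vorticity supported away from the wall \cite{Ma}, and near concave shear layers in Gevrey classes \cite{GMM}. In finite regularity it can fail \cite{Gr,GN}, and even concave profiles carry growing Tollmien--Schlichting waves \cite{GGN,BG}. A theorem for general monotone data therefore needs some information on the Navier--Stokes flow, and the question is how little will do.

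For convergence to the Euler flow in $L^2$, this question was answered by Kato \cite{Ka}. Criteria involving a tangential derivative, the sign of the vorticity, or the product $u^\nu v^\nu$ were found in \cite{Wa,CKV,CEIV}. These are the results closest to ours, but they do not identify the flow inside the layer. We know of no comparable criterion for the unsteady expansion.

The natural candidate is Prandtl's own starting point, that the vertical velocity in the layer is $O(\sqrt\nu)$. It is not clear that a bound without derivatives can select the classical solution. Indeed, Luo and Xin \cite{LX} showed that the three-dimensional Prandtl system has many H\"older continuous solutions with the same monotone data, all with bounded vertical velocity. They also observed that their construction does not seem to apply in two dimensions.

The purpose of this paper is to show that in two dimensions a much weaker bound on $v^\nu$ alone implies the whole of Prandtl's prediction, and to find the exact exponent at which this stops being true.

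We first describe the layers and the data. If $\Omega>0$, the Crocco function $W$ is defined by $\Omega(t,x,y)=W(t,x,u^P(t,x,y))$.

\begin{Definition}\label{D1}
A classical solution of \eqref{Pr} on $[0,T]$ with $\Omega>0$ is a \emph{monotone layer} if $W(t,x,\xi)$ is $C^3$ on $\{0\le\xi<U\}$ and, with $d=U-\xi$ and some $M_0\ge1$,
\begin{gather}
d^{M_0}\les W\les d^{1/M_0},\qquad |\nabla_{x,\xi}W|+|\nabla^2_{x,\xi}W|\les d^{-M_0},\label{W1}\\
|WW_{\xi\xi}|\les1,\qquad |W_x+U_xW_\xi|+d|W_\xi|\les d^{-1/2}W,\label{W2}\\
\Omega_0:=\Omega|_{t=0}\les(1+y)^{-4},\qquad \p_y\Omega_0\le0\ \text{ for }y\ge M_0.\label{W3}
\end{gather}
\end{Definition}

These bounds restrict only the behaviour as $y\to\infty$. Note that $W_\xi=\Omega_y/\Omega$ and $WW_{\xi\xi}=\p_y(\Omega_y/\Omega)$. Gaussian, exponential and algebraic tails are allowed. In particular the definition covers the solutions of \cite{MW} of high Sobolev order with decay exponent at least $4$, if the initial tail is concave. Inflection points and adverse pressure gradients are permitted.

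\begin{Definition}\label{D2}
Let $\kappa>0$ and $T_\nu\le T$. Strong solutions of \eqref{NS} on $[0,T_\nu]$ form a \emph{$\kappa$-admissible family} if $\bu_0^\nu$ is divergence free and zero on the wall, $\bu^\nu_0-\bu^E_0\in H^2$, and
\begin{gather}
\|\bu^\nu_0-\bu^E_0\|_{L^2}\les\nu^\kappa,\qquad \|\nabla^2\bu_0^\nu\|_{L^\infty}\les\nu^{-5/4},\label{I1}\\
|\omega_0^\nu-\omega_0^E-\eps^{-1}\Omega_0|\les\nu^\kappa\eps^{-1}\Omega_0+(1+y)^{-1}+\nu^\kappa.\label{I2}
\end{gather}
The force must be divergence free and tangent to the wall, with $\|\bff^\nu(t)\|_{L^2}+\|\operatorname{curl}\bff^\nu(t)\|_{L^\infty}\les\nu$.
\end{Definition}

The layer itself has second derivatives of size $\nu^{-1}$, so \eqref{I1} leaves room for perturbations at scales well below its thickness. Our main result is the following.

\begin{Theorem}\label{T1}
Consider a monotone layer and a $\kappa$-admissible family. Suppose that, for some constant $M$,
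\begin{equation}\label{H}
|v^\nu(t,x,z)|\le M\big(z+\nu^{\frac13+\kappa}\big)\qquad\text{for }\ 0\le t\le T_\nu,\ \ 0\le z\le\nu^{\frac13}.
\end{equation}
Then there are $c,C>0$ such that, for small $\nu$, uniformly on $[0,T_\nu]\times\overline\cO$,
\begin{gather}
\big|u^\nu-u^E-(u^P-U)(t,x,z/\eps)\big|+|v^\nu-v^E|\le C\nu^c,\label{C1}\\
\big|\eps\,\omega^\nu-\Omega(t,x,z/\eps)\big|\le C\nu^c.\label{C2}
\end{gather}
The constants do not depend on $T_\nu$.
\end{Theorem}

On the wall, \eqref{C2} is Prandtl's law for the skin friction. One may take for $T_\nu$ the first time at which \eqref{H} is violated. Thus back flow and every other leading-order failure of the expansion must be preceded by a vertical motion much stronger than $\sqrt\nu$. Since $|v^E|\les z$, we obtain in particular that Prandtl's scaling assumption implies his conclusion.

\begin{Corollary}\label{Cor}
Consider a monotone layer and an admissible family on $[0,T]$. If $v^\nu-v^E=O(\sqrt\nu)$ uniformly for $z\le\nu^{1/3}$, then \eqref{C1} and \eqref{C2} hold on all of $[0,T]$.
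\end{Corollary}

The exponent in \eqref{H} cannot be lowered.

\begin{Theorem}\label{T2}
There are a constant Euler flow, a monotone shear layer and $c_0>0$ with the following property. For each $a\in(0,\frac1{10})$ there is an $\frac a2$-admissible family, with $T_\nu\to0$ and $\bff^\nu=O(\nu^\infty)$, such that for small $\nu$
\[
\sup_{[0,T_\nu]\times\cO}|v^\nu|\le\nu^{\frac13-a},\qquad \sup_x\big|\eps\,\omega^\nu(T_\nu,x,0)-\Omega(T_\nu,0)\big|\ge c_0 .
\]
\end{Theorem}

\begin{Remark}\rm
The sharpness concerns \eqref{C2}, and the example uses a force smaller than every power of $\nu$, as is done in \cite{GN}. We do not decide the endpoint $\nu^{1/3}$, nor the best exponent for \eqref{C1} alone.
\end{Remark}

\begin{Remark}\rm
Even Corollary \ref{Cor} fails in three dimensions, because of secondary flows. Let $(w_2,w_3)$ be a planar no-slip Navier--Stokes flow of viscosity one. Let $w_1$ be advected and diffused by it, with $w_1=0$ on the wall and $w_1|_{t=0}=u^P_0(y)$. For $1/\eps\in\mathbb N$, the field $(w_1,\eps w_2,\eps w_3)(t,x_2/\eps,z/\eps)$ solves the Navier--Stokes equations with viscosity $\nu$, and its vertical velocity is $O(\sqrt\nu)$. Yet $w_1-u^P$ is independent of $\nu$, and its initial time derivative is $-w_3\Omega_0$. This is the classical lift-up effect \cite{EP}.
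\end{Remark}

Let us comment on the proof. In the variables of the layer, \eqref{H} allows a vertical velocity $V$ of size almost $\nu^{-1/6}$. The Reynolds stress and the pressure gradient may then be large, so neither an energy estimate nor a compactness argument applies directly. What replaces them is special to two dimensions. Since $\p_xu=-\p_yv$, a bound on $v$ is a form of tangential regularity for $u$. In three dimensions it says nothing about horizontal shear waves, which are the building blocks of \cite{LX}.

We compare the vorticity with $W(t,x,u)$, evaluated at the Navier--Stokes velocity. Their difference is a nonlinear form of the good unknowns of \cite{AWXY,MW}. Its equation contains $v$ only as a drift, and its only large source is the pressure. The two main new steps are a comparison principle that tolerates this source, and a duality estimate that recovers the vorticity on the wall. Both require exactly that $\eps V^3$ be small. The use of barriers in Crocco's variable goes back to \cite{OS}, and the conservation law for $1/W$ is the one used in \cite{XZ}.

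Section \ref{S2} states the bootstrap lemma behind Theorem \ref{T1}. Section \ref{S3} treats the outer flow and the pressure, and Section \ref{S4} contains the two main estimates. The theorems are proved in Section \ref{S5}. Two auxiliary lemmas are proved in the appendices.

\subsection*{Notations}
We take $\T=\R/2\pi\mathbb Z$. We write $a\les b$ if $a\le Cb$ with $C$ independent of $\nu$ and $T_\nu$, and $\nu$ is always small. We set $D_\ell f(x)=f(x+\ell)-f(x)$. For dyadic $\lambda\ge1$, $f_\lambda$ is the Littlewood--Paley piece of $f$ with tangential frequencies $\lambda/2\le|k|\le2\lambda$. A strong solution has $\bu^\nu-\bu^E\in W^{2,1}_q$ for all $2\le q<\infty$, so $\nabla\bu^\nu$ is bounded and continuous.

\section{Brief Outline and the Main Bootstrap Lemma}\label{S2}

\subsection{Brief outline}
Decreasing $\kappa$ weakens all the hypotheses, so we assume $\kappa\le1/24$. Set
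\[
L=|\log\nu|,\quad A=\nu^{\frac13+\kappa},\quad V=\nu^{-\frac16+\frac\kappa2},\quad z_1=\nu^{\frac\kappa2},\quad \delta=\nu^{\frac\kappa{12}} .
\]
Then $A/\eps=z_1V$ and $\eps V^3=z_1^3$. The quantity to be controlled is the error in the skin friction,
\[
m(t)=\sup_{t'\le t}\ \sup_x\big|\eps\,\omega^\nu(t',x,0)-\Omega(t',x,0)\big| .
\]
While $m$ is small, the maximum principle bounds the vorticity, and this gives a bound on the pressure. The comparison principle then bounds the error in the whole layer by $m$. Finally the duality estimate bounds $m(t)$ by an integral of earlier errors.

\subsection{The main bootstrap lemma}
Let $M_1=M+2\|\p_zv^E\|_{L^\infty}+1$.

\begin{Lemma}\label{Lboot}
Under the hypotheses of Theorem \ref{T1}, let $T_1\le T_\nu$ and suppose that
\begin{equation}\label{boot}
m(T_1)\le L^{-2},\qquad |v^\nu|\le M_1(z+A)\ \text{ on }[0,T_1]\times\cO .
\end{equation}
Then $m(T_1)\les\nu^c$ and $|v^\nu|\le(M_1-\frac12)(z+A)$ on $[0,T_1]\times\cO$. The constants, including $c>0$, are independent of $T_1$.
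\end{Lemma}

Throughout Sections \ref{S3} and \ref{S4} we assume \eqref{boot} and take $t\le T_1$.

\section{The Outer Flow and the Pressure}\label{S3}

\subsection{Preliminaries}
We use two local estimates. The first comes from
\begin{equation}\label{ell}
\Delta v^\nu=-\p_x\omega^\nu,\qquad \nabla u^\nu=(-\p_zv^\nu,\ \omega^\nu+\p_xv^\nu).
\end{equation}
On discs $B_{2r}\subset\cO$, and on half-discs centred on the wall, it gives
\begin{equation}\label{CZ}
r^{-1/4}\|\nabla\bu^\nu\|_{L^8(B_r)}+r^{-1}\operatorname{osc}_{B_r}\bu^\nu\les\sup_{B_{2r}}\big(r^{-1}|v^\nu|+|\omega^\nu|\big).
\end{equation}
The second is \cite[Theorem 2.2]{SS}, applied to planar flows. Let $(\mathbf w,p)$ be a strong solution of the Stokes system with force $\mathbf g$ in the unit parabolic half-cylinder $Q_1^+$, with $\mathbf w=0$ on the flat side. Then
\begin{equation}\label{Stokes}
\|\mathbf w\|_{W^{2,1}_8(Q^+_{1/2})}\les\|\mathbf g\|_{L^8(Q^+_1)}+\|\nabla\mathbf w\|_{L^8(Q^+_1)}+\|p\|_{L^8(Q^+_1)} .
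\end{equation}
The left side controls the $C^{1/2}$ norm of $\nabla\mathbf w$ in space.

\subsection{The outer flow}

\begin{Lemma}\label{Lout}
There is $z_2=C_0A$, with $C_0\ge1$, such that
\begin{gather}
-C\le\omega^\nu\le C/\eps,\qquad |\bu^\nu|\les1\qquad\text{in }\cO,\label{o1}\\
|\bu^\nu-\bu^E|\les z_1,\qquad|\omega^\nu-\omega^E|\les A/z+z_1\qquad\text{for }z\ge z_2,\label{o2}\\
u^\nu(t,x,z)\le u^\nu(t,x,z')+Cz_1\qquad\text{for }0\le z\le z'\le z_2.\label{o3}
\end{gather}
Moreover $|v^\nu|\le(M_1-\frac12)(z+A)$ in $\cO$.
\end{Lemma}

\begin{proof}
\emph{Step 1.} By \eqref{boot}, $0\le\omega^\nu\les1/\eps$ on the wall. The vorticity bound in \eqref{o1} follows from \eqref{I2} and the maximum principle. Let $\bar z'=M_1(\bar z+A)$ and $\bar z(0)=0$. For large $K$, the function $Ce^{Kt}(1+\eps^3(z-\bar z)^{-4})$ is a supersolution of the vorticity equation on $z\ge\bar z+\eps$. By \eqref{W3} it dominates $\omega^\nu$ on the parabolic boundary. Since $\bar z\les A$ and $\eps^3\le A^4$, we get $|\omega^\nu|\les1$ for $z\ge z_2/2$, with a suitable $C_0$.

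\emph{Step 2.} In the energy identity for $\tilde\bu=\bu^\nu-\bu^E$, the boundary term is $\nu\int_{z=0}(\omega^\nu-\p_zu^E)U=O(\eps)$. Gronwall's inequality gives $\|\tilde\bu\|_{L^2}\les\nu^\kappa=z_1^2$. The div--curl estimate on discs of radius $z_1/2$ then yields $|\tilde\bu|\les z_1$ for $z\ge z_1$. At a height $z\in[z_2,z_1]$, \eqref{CZ} and \eqref{boot} bound the oscillation of $\bu^\nu$ on the disc of radius $z/4$ by $Cz$. Summing along a vertical chain of such discs proves the first part of \eqref{o2}.

Consequently $(\p_t+\bu^\nu\cdot\nabla-\nu\Delta)(\omega^\nu-\omega^E)=O(z_1)$ for $z\ge z_2$. The barrier $Ce^{Kt}(A/z+z_1)$ gives the second part.

\emph{Step 3.} For $z\le4z_2$ we have $|v^\nu|\les A$. By \eqref{CZ} with radius $\nu^{3/4}$, the velocity varies there by $O(r/\eps)$ over any distance $r\ge\nu^{3/4}$. By incompressibility, the average of $u^\nu$ over $[z,z+r]$ has tangential derivative $O(A/r)$. Hence
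\begin{equation}\label{incr}
|D_\ell u^\nu|\les r/\eps+A|\ell|/r\qquad\text{for }z\le2z_2,\quad \nu^{3/4}\le r\le A.
\end{equation}
For $|\ell|\le A$ and $r=A\sqrt\eps$ this is $O(z_1)$. Now integrate $\omega^\nu\ge-C$ over $[x,x+A]\times[z,z']$ and divide by $A$. The vertical sides contribute $O(A)$ to the circulation, and \eqref{o3} follows. Together with \eqref{o2} and the no-slip condition, it shows that $\bu^\nu$ is bounded.

\emph{Step 4.} Let $z_0=\nu^{1/3}$. For $z\le z_0$ the last assertion is contained in \eqref{H}. For $z\ge z_0$ we have $\Delta(v^\nu-v^E)=-\p_x(\omega^\nu-\omega^E)$ with $|\omega^\nu-\omega^E|\les z_1$. The solution with zero data on $z=z_0$ is log-Lipschitz, and therefore $O(Lz_1z)$. The harmonic remainder is at most $(M+\|\p_zv^E\|_{L^\infty})(z_0+A)$ by \eqref{H}. Since $Lz_1\to0$, the proof is complete.
\end{proof}

\subsection{The pressure}
The divergence of the momentum equation can be written as $-\Delta(p^\nu+(v^\nu)^2)=2\p_x(v^\nu\omega^\nu)$, and likewise for the Euler flow. Thus $q=p^\nu+(v^\nu)^2-p^E-(v^E)^2$ solves
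\[
-\Delta q=2\p_xF,\qquad \p_zq|_{z=0}=-\nu\p_x\omega^\nu,\qquad F=v^\nu\omega^\nu-v^E\omega^E .
\]
Its tangential mean does not depend on $z$. For $k\neq0$,
\begin{equation}\label{qhat}
\hat q(k,z)=i\operatorname{sgn}k\Big[\int_0^\infty\big(e^{-|k||z-z'|}+e^{-|k|(z+z')}\big)\hat F(k,z')\,dz'+\nu e^{-|k|z}\hat\omega^\nu(k,0)\Big].
\end{equation}
Let $q'$, $q''$ and $q^S$ be the contributions of $F1_{z\le z_2}$, of $F1_{z>z_2}$ and of the boundary term.

For $z>z_2$ we have $|F|\les z_1$, by \eqref{o2} and $|v^E|\les\min(z,1)$. For $z\le z_2$ we have $|F|\les A(1+|\omega^\nu|)$. Here the sign of the vorticity matters. Because $\omega^\nu\ge-C$ and $\bu^\nu$ is bounded, Stokes' theorem shows that the mean of $|\omega^\nu|$ over any square of side $1/\lambda$ is $O(\min(1/\eps,\lambda))$.

After localization to frequency $\lambda$, the multiplier $\operatorname{sgn}(k)e^{-|k|z}$ has a kernel bounded by $C\lambda e^{-\lambda z/4}(1+\lambda|x|)^{-2}$. Each derivative costs a factor $\lambda$. Therefore
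\begin{equation}\label{qest}
\begin{gathered}
\lambda|q'_\lambda|+|\nabla q'_\lambda|\les A\min(1/\eps,\lambda),\qquad |\p_z^2q'_\lambda|\les\lambda A/\eps,\\
\lambda|q''_\lambda|+|\nabla q''_\lambda|\les z_1,\\
|\nabla^jq^S_\lambda|\les\nu\lambda^je^{-\lambda z/4}\|\omega^\nu_\lambda|_{z=0}\|_{L^\infty}\les\eps\lambda^je^{-\lambda z/4}.
\end{gathered}
\end{equation}
The bound on $\p_z^2q'_\lambda$ is read off from the Poisson equation.

\begin{Lemma}\label{Lwall}
Measure lengths in units of $\nu^{3/4}$, time in units of $\eps$, and velocities in units of $\nu^{1/4}$. In these units, $\nabla\bu^\nu(t)$ is bounded in $C^{1/2}$ on the region corresponding to $z\le3z_2$, and $|\nabla v^\nu|\les\delta$ there.
\end{Lemma}

\begin{proof}
In these units the viscosity is one, $|\omega^\nu|\les1$ and $|v^\nu|\les\nu^{1/12}$. Also $|\nabla^2\bu_0^\nu|\les1$ by \eqref{I1}, and $\nabla\bu^\nu$ is bounded in $L^8$ on unit discs by \eqref{CZ}.

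The unit of pressure is $\eps$. On a half-disc of physical radius $O(\nu^{3/4})$, the functions $p^E$, $(v^\nu)^2$ and $(v^E)^2$ oscillate by $O(\eps)$. By \eqref{qest}, $q'+q''$ oscillates by $O(L\nu^{3/4}A/\eps)=O(\eps)$, and $|\nabla q^S|\les\eps/z$. So, up to a function of time, the rescaled pressure is bounded in $L^8$ on such half-discs. Apply \eqref{Stokes} to $\bu^\nu-\bu^\nu_0$, extended by zero to $t<0$. This gives the H\"older bound within bounded distance of the wall.

Away from the wall, pass to the frame of a fluid particle. The vorticity is then a bounded solution of a heat equation with locally bounded drift, bounded source and Lipschitz initial value. It is therefore bounded in $C^{1/2}$, and so is $\nabla\bu^\nu$ by \eqref{ell}. Finally, interpolation gives $|\nabla v^\nu|\les\nu^{1/36}\le\delta$.
\end{proof}

In particular $|\p_zu^\nu|\les1/\eps$, so \eqref{incr} holds for all $0<r\le A$. Optimizing in $r$, and using $|u^\nu|\les1$ for large $\ell$, we find
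\begin{equation}\label{half}
|D_\ell u^\nu|\les(A|\ell|/\eps)^{1/2}\qquad\text{for }z\le2z_2 .
\end{equation}
In the units of Lemma \ref{Lwall} this gives $|u^\nu_\lambda|\les(A/(\eps^2\lambda))^{1/2}$. Interpolating with the $C^{1,1/2}$ bound, and using $\omega^\nu=\p_zu^\nu$ on the wall, we obtain
\begin{equation}\label{qS}
\sum_{\lambda>V/\eps}|q^S_\lambda|\les\eps\sum_{\lambda>V/\eps}\Big(\frac A{\eps^2\lambda}\Big)^{1/6}\les\eps\delta .
\end{equation}

\subsection{The equations in the layer}
We now use the variable $y=z/\eps$ on the strip $S=\T\times(0,R)$, where $R=z_2/\eps\le V$. Set
\[
u=u^\nu,\qquad v=v^\nu/\eps,\qquad \omega=\eps\omega^\nu=u_y-\eps^2v_x,\qquad\psi=\int_0^yu\,dy',
\]
and $\cL=\p_t+u\p_x+v\p_y-\p_y^2-\eps^2\p_x^2$. The preceding results give
\begin{gather}
|v|\les V,\quad|u_y|\les1,\quad|\eps u_x|+|\eps^2v_x|\les\delta,\quad |D_\ell u|^2+|D_\ell\psi|\les V|\ell|,\label{k1}\\
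-C\delta\le u\le U+C\delta\ \text{ in }S,\qquad|u-U|+|\omega|\les\delta\ \text{ on }y=R.\label{k2}
\end{gather}

\begin{Lemma}\label{Leq}
In $S$ one has $\cL\omega=O(\delta)$ and
\[
\cL u=-P_x-\Pi+O(\delta),\qquad \Pi=\p_x\pi+\sum_{\lambda\le V/\eps}\Pi_{(\lambda)} .
\]
Here $|\pi|\les\eps\delta$, the function $\Pi_{(\lambda)}$ has frequencies $\lambda/2\le|k|\le2\lambda$, and
\begin{equation}\label{Pi}
|\Pi_{(\lambda)}|\les B_\lambda:=V\min(1,\eps\lambda),\qquad |\p_y^j\Pi_{(\lambda)}|\les(\eps\lambda)^jV\quad(j=1,2).
\end{equation}
\end{Lemma}

\begin{proof}
Take $\Pi_{(\lambda)}=\p_x(q'_\lambda+q^S_\lambda)$ and $\pi=(v^E)^2-(v^\nu)^2+\sum_{\lambda>V/\eps}q_\lambda$. The bounds follow from \eqref{qest} and \eqref{qS}. The remaining terms are the force, $\p_x(p^E-P)$ and $\sum_{\lambda\le V/\eps}\p_xq''_\lambda$. They are $O(Lz_1)=O(\delta)$.
\end{proof}

The sum over $\lambda$ has $O(L)$ terms. For each of them,
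\begin{equation}\label{small}
B_\lambda(V/\lambda)^{1/2}+\eps V^2+\eps^2\lambda V^2\les(\eps V^3)^{1/2}\les L^{-2}\delta .
\end{equation}

Let $\cT=\p_t+\xi\p_x-P_x\p_\xi$. For a function $Z(t,x,\xi)$, the chain rule gives
\begin{equation}\label{chain}
\begin{aligned}
\cL[Z(t,x,u)]={}&\cT Z-(\Pi+O(\delta))Z_\xi-(u_y^2+\eps^2u_x^2)Z_{\xi\xi}\\
&-2\eps^2u_xZ_{x\xi}-\eps^2Z_{xx}.
\end{aligned}
\end{equation}
The same computation for \eqref{Pr} yields Crocco's problem
\begin{equation}\label{Crocco}
\cT W=W^2W_{\xi\xi},\qquad WW_\xi|_{\xi=0}=P_x .
\end{equation}
We extend $W$ by zero to $\xi\ge U$. By \eqref{W1} it is then H\"older continuous in $\xi$. We also extend it as a positive $C^3$ function to small negative $\xi$, where the equation holds with an error $O(|\xi|)$.

\section{Estimates of the Vorticity and the Skin Friction}\label{S4}

\subsection{A comparison principle}
The term $\Pi$ is large. Nevertheless, barriers for \eqref{Crocco} remain barriers for the Navier--Stokes vorticity. Put $N=\delta^{-1/10}$.

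\begin{Lemma}\label{Lcomp}
Let $Z$ be $C^1$ in $t$ and $C^2$ in $(x,\xi)$ for $-C\delta\le\xi\le U+C\delta$, with $|\nabla^j_{x,\xi}Z|\les N$ for $j\le2$. Fix a sign and $\eta\in[\delta^{1/10},1]$. Assume that
\begin{equation}\label{bar}
\pm(w^2Z_{\xi\xi}-\cT Z)\le CN\delta\qquad\text{whenever }0\le\pm(w-Z)\le\eta .
\end{equation}
If $g=\pm(\omega-Z(t,x,u))$ is negative on the parabolic boundary of $[0,t_1]\times S$, then $g<\eta$ in $[0,t_1]\times S$.
\end{Lemma}

\begin{proof}
We work up to the first time at which $g$ reaches $\eta$. Set $a=\pm Z_\xi(t,x,u)$ and $\nabla_\eps=(\eps\p_x,\p_y)$, so that $|a|+|\nabla_\eps a|\les N$. By \eqref{chain} and \eqref{k1}, we have $\cL g\le a\Pi+CN\delta$ on $\{g>0\}$.

Fix a large integer $n$. Let $\Phi(g)=g_+^{n-1}$, which vanishes near $y=0$ and $y=R$, and let
\[
Q=\int_S\big(g_+^{n-2}+g_+^{n-3}|\nabla_\eps g|\big).
\]
Then
\begin{equation}\label{Ln}
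\frac1n\frac d{dt}\int_Sg_+^n+(n-1)\int_Sg_+^{n-2}|\nabla_\eps g|^2\le\int_Sa\Phi(g)\Pi+CN\delta Q .
\end{equation}
We claim that the integral on the right is $O(N^2\delta Q)$. For $\p_x\pi$ this follows from one integration by parts, since $|\pi|\les\eps\delta$.

Now fix $\lambda$. Let $K$ be an even real Schwartz function of mean zero whose Fourier transform equals one on $\frac12\le|k|\le2$. Then
\begin{equation}\label{rep}
\int_S f\,\Pi_{(\lambda)}=\int_\R\lambda K(\lambda\ell)\int_S\Pi_{(\lambda)}D_\ell f\;d\ell .
\end{equation}
In the bounds below we omit a factor $1+\lambda|\ell|$, which is harmless in \eqref{rep}. By \eqref{k1}, the increments $D_\ell a$ and $D_\ell[Z(t,x,u)]$ are $O(N(V/\lambda)^{1/2})$. For $f=a\Phi(g)$, the term containing $D_\ell a$ is thus $O(NB_\lambda(V/\lambda)^{1/2}Q)$. It remains to bound $\int_Sb\,D_\ell\Phi(g)$ from above, for both choices $b=\pm a\Pi_{(\lambda)}$.

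Let $B=\sup|b|\les NB_\lambda$ and $g^\ell=g(\cdot+\ell)$. Since $\Phi$ is convex and $B+b\ge0$,
\[
b\,D_\ell\Phi(g)\le(B+b)\,\Phi'(g^\ell)\,D_\ell g-B\,\Phi'(g)\,D_\ell g .
\]
Each weight now involves $g$ at a single point, so its derivatives are controlled by $Q$. It suffices to estimate $\int_S\tilde b\,\Psi D_\ell g$, where $\tilde b\in\{B+b,B\}$ and $\Psi\in\{\Phi'(g^\ell),\Phi'(g)\}$. We have
\[
\pm D_\ell g=-D_\ell[Z(t,x,u)]-\eps^2\p_xD_\ell v+\p_yD_\ell u .
\]
The first term contributes $O(N^2B_\lambda(V/\lambda)^{1/2}Q)$.

In the second term we integrate by parts in $x$. Since $|\p_x\tilde b|\les NV(\lambda+1/\eps)$, it contributes $O(N(\eps V^2+\eps^2\lambda V^2)Q)$.

In the third term we integrate by parts in $y$. If the derivative falls on $\Psi$ or on $a$, the result is $O(NB_\lambda(V/\lambda)^{1/2}Q)$. If it falls on $\Pi_{(\lambda)}$, we use $D_\ell u=\p_yD_\ell\psi$ and integrate by parts again:
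\[
\Big|\int_SD_\ell\psi\ \p_y\big(a\Psi\,\p_y\Pi_{(\lambda)}\big)\Big|\les\frac V\lambda\,N(\eps\lambda V+\eps^2\lambda^2V)\,Q .
\]
Summing over $\lambda$ and using \eqref{small} proves the claim.

Since $N^2\delta=\delta^{4/5}$, Young's inequality turns \eqref{Ln} into
\[
\frac d{dt}\int_Sg_+^n\les\delta^{4/5}\int_Sg_+^{n-4}\les\int_Sg_+^n+R\,\delta^{n/5}.
\]
Hence $\int_Sg_+^n\les R\delta^{n/5}$. If $g=\eta$ at some point, Lemma \ref{Lwall} shows that $g\ge\eta/2$ on a set of measure at least $\nu^C$, with $C$ independent of $n$. Then $\nu^C\delta^{n/10}\les R\delta^{n/5}$, which is false for large $n$ and small $\nu$.
\end{proof}

\subsection{The vorticity in the layer}

\begin{Lemma}\label{Lbulk}
There is a positive power $\delta_1\ge\delta^{1/8}$ of $\nu$ such that
\[
|\omega-W(t,x,u)|+|u_y-W(t,x,u)|\les m(t)+\delta_1\qquad\text{in }S .
\]
\end{Lemma}

\begin{proof}
We first check that
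\begin{equation}\label{init}
|\omega-\Omega_0|\les\delta,\qquad|u-u^P|\les\delta^{1/2}\qquad\text{at }t=0 .
\end{equation}
The first bound is \eqref{I2}. For $y\le\delta^{-1/2}$, the second follows by integrating $u_y=\Omega_0+O(\delta)$. For larger $y$, both $u$ and $u^P$ are $U+O(\delta^{1/2})$, by \eqref{W3}, \eqref{o3} and \eqref{k2}.

Let $\sigma$ be a small positive power of $\delta$, and let $\eta=\sigma^{M_0+1}$. We choose the power so small that three things hold: $\eta\ge\delta^{1/10}$; the function $W$ varies by at most $\sigma$ over $\xi$-distances $O(\delta^{1/2})$; and the barriers below have derivatives $O(N)$. This is possible by \eqref{W1}. Fix $t_1\le T_1$ and a large constant $K$.

\emph{The upper barrier.} Let $s(t,x)$ solve $s_t+(Us)_x=0$ with $s(0)=\sigma$. Then $s$ is comparable to $\sigma$, and $|s_x|\les\sigma$. Set
\[
Z=(1+\theta)\,W(t,x,\xi-s),\qquad\theta=K\big(m(t_1)+\sigma^{1/2}\big)e^{Kt}.
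\]
In this step $W$ and $d$ are evaluated at $\xi-s$. Thus $d\gtrsim\sigma$, $|U-\xi|\les d$ and $\eta\le\sigma^{1/2}W$. By \eqref{Crocco} and \eqref{W2},
\begin{align*}
\cT[W(t,x,\xi-s)]&=(\cT W)+s(W_x+U_xW_\xi)+(U-\xi)s_xW_\xi\\
&=W^2W_{\xi\xi}+O(\sigma^{1/2}W).
\end{align*}
If $0\le w-Z\le\eta$, then $|w-W|\le2\theta W$. Therefore
\begin{align*}
w^2Z_{\xi\xi}-\cT Z&=(1+\theta)(w^2-W^2)W_{\xi\xi}-K\theta W+O(\sigma^{1/2}W)\\
&\le(C-K)\theta W\le0 .
\end{align*}
On $y=0$ we have $\omega<Z$ by the definition of $m$. On $y=R$ it follows from \eqref{k2} and $Z\gtrsim\sigma^{M_0}$. At $t=0$, \eqref{init} gives $u^P-2\sigma\le u-s\le u^P$, while \eqref{W3} gives $\p_\xi\log W\le C$. So $\Omega_0\le(1+C\sigma)W$, and again $\omega<Z$. Lemma \ref{Lcomp} yields $\omega<Z+\eta$.

\emph{The lower barrier.} Let $\beta$ be smooth and convex, with $\beta(r)=0$ for $r\le1$ and $\beta(r)=r-2$ for $r\ge3$. Then $\beta-r\beta'\le-\beta'$. With $W=W(t,x,\xi)$, set
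\[
Z=\zeta\,\beta(W/\zeta)-\eta,\qquad\zeta=K\big(m(t_1)+\sigma\big)e^{Kt}.
\]
We have $(W-2\zeta)_+\le Z+\eta\le(W-\zeta)_+$. By \eqref{init}, \eqref{k2} and the definition of $m$, it follows that $Z<\omega$ on the parabolic boundary. Dropping the term with $\beta''\ge0$ gives
\[
\cT Z-w^2Z_{\xi\xi}\le\beta'(W/\zeta)\big[(W^2-w^2)W_{\xi\xi}+C\delta-K\zeta\big].
\]
If $\beta'>0$ and $0\le Z-w\le\eta$, then $|w-W|\le4\zeta\le4W$. The bracket is then at most $(C-K)\zeta\le0$. Lemma \ref{Lcomp} yields $\omega>Z-\eta$.

The lemma follows from these two bounds at $t=t_1$, the H\"older continuity of $W$, and $u_y-\omega=O(\delta)$.
\end{proof}

\subsection{The skin friction}

\subsubsection{A weak form of Crocco's equation}
Let $\xi_0=\frac12\min U$. By Lemma \ref{Lbulk}, $u_y\gtrsim1$ wherever $u\le\xi_0$. So this set is a strip of bounded height along the wall, on which $\xi=u$ may replace $y$. Write $u_y=w(t,x,\xi)$ there, and set $r=1/w-1/W$. Then
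\begin{equation}\label{r}
|r|\les m(t)+\delta_1 .
\end{equation}
Let $\varphi(t,x,\xi)$ be smooth, supported in $\xi<\xi_0$, with $\varphi_\xi|_{\xi=0}=0$. Integrate \eqref{chain} for $Z=\varphi$ over $S$. There are no boundary terms, and $\int_Su_x\varphi_{x\xi}=-\int_S\varphi_{xx}$. Changing variables gives
\begin{gather*}
\frac d{dt}\iint\frac\varphi w\,dx\,d\xi=\iint\Big(\frac{\cT\varphi+\eps^2\varphi_{xx}}w-w\varphi_{\xi\xi}\Big)dx\,d\xi-\mathcal E,\\
\mathcal E=\int_S\big[(\Pi+O(\delta))\varphi_\xi+\eps^2u_x^2\varphi_{\xi\xi}\big].
\end{gather*}
By \eqref{Crocco}, $W$ satisfies the same identity with $\eps=0$ and $\mathcal E=0$. We subtract, using $w-W=-wWr$:
\begin{equation}\label{dual}
\frac d{dt}\iint\varphi r=\iint\big(\cT\varphi+\eps^2\varphi_{xx}+wW\varphi_{\xi\xi}\big)r-\mathcal E+O(\eps^2\|\varphi\|_{L^1}).
\end{equation}

\subsubsection{The test function}
Let $\mathsf B$ be a Brownian motion from $0$ with generator $\p_\xi^2$. The following lemma is proved in Appendix \ref{A}.

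\begin{Lemma}\label{Lker}
The pair $(\int_0^1|\mathsf B_t|\,dt,\ |\mathsf B_1|)$ has a density $G(X,\xi)$ that is a Schwartz function on $\R\times[0,\infty)$, with $G_\xi|_{\xi=0}=0$.
\end{Lemma}

Fix $(t_0,x_0)$ and let $W_0=W(t_0,x_0,0)$. Define
\[
\Gamma(\tau,X,\xi)=e^{\eps^2\tau\p_X^2}\Big[\frac1{W_0^2\tau^2}\,G\Big(\frac X{W_0\tau^{3/2}},\frac\xi{W_0\tau^{1/2}}\Big)\Big].
\]
This is a probability density, and $\Gamma_\tau+\xi\Gamma_X=W_0^2\Gamma_{\xi\xi}+\eps^2\Gamma_{XX}$. Let $\chi(\xi)$ be a cutoff equal to one near $0$ and supported in $\xi<\xi_0$. We take
\[
\varphi=\chi(\xi)\sum_{j\in\mathbb Z}\Gamma(\tau,\ x_0-x+2\pi j,\ \xi),\qquad\tau=t_0-t+\eps\delta^{1/2}.
\]
By scaling, the following bounds hold in $L^1(dx\,d\xi)$:
\begin{gather*}
\|\varphi\|\le1,\qquad\|\varphi_{\xi\xi}\|\les\tau^{-1},\qquad\|\varphi_{x\xi}\|\les\tau^{-2},\\
\|\varphi_\xi\|+\|(|x-x_0|+\xi)\varphi_{\xi\xi}\|+\|\cT\varphi+\eps^2\varphi_{xx}+W_0^2\varphi_{\xi\xi}\|\les\tau^{-1/2}.
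\end{gather*}
Moreover $|wW-W_0^2|\les m+\delta_1+\tau+|x-x_0|+\xi$. So the first term on the right of \eqref{dual} is bounded by
\begin{equation}\label{main}
C\tau^{-1/2}(m(t)+\delta_1)+C\tau^{-1}(m(t)+\delta_1)^2 .
\end{equation}

\subsubsection{The pressure terms}
Integrating by parts in the term $\p_x\pi$, we see that everything in $\mathcal E$ other than the $\Pi_{(\lambda)}$ is
\[
O\big(\delta\tau^{-1/2}+\delta^2\tau^{-1}+\eps\delta\tau^{-2}\big).
\]
The time integral of this is $O(\delta^{1/2})$.

For $\mathcal E_\lambda=\int_S\Pi_{(\lambda)}\varphi_\xi(t,x,u)$ we have the direct bound $|\mathcal E_\lambda|\les V\tau^{-1/2}$. There is also a second bound. For $\xi<\xi_0$, the set of $y$ for which $\xi$ lies between $u(x,y)$ and $u(x+\ell,y)$ has length $O(\|D_\ell u\|_{L^\infty})$. Hence
\[
\int_S\big|D_\ell[\varphi_\xi(t,x,u)]\big|\les|\ell|\,\|\varphi_{x\xi}\|+(V|\ell|)^{1/2}\|\varphi_{\xi\xi}\| .
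\]
By \eqref{rep}, \eqref{small} and $B_\lambda\le\eps\lambda V$, the two bounds combine to give
\[
|\mathcal E_\lambda|\les V\min(\tau^{-1/2},\eps\tau^{-2})+(\eps V^3)^{1/2}\tau^{-1}.
\]
The two entries of the minimum agree at $\tau=\eps^{2/3}$, so the first term has integral $O(V\eps^{1/3})=O(z_1)$. Summing over $\lambda$, we conclude that
\begin{equation}\label{E}
\int_0^{t_0}|\mathcal E|\,dt\les\delta^{1/2}.
\end{equation}

\subsubsection{End of the proof of Lemma \ref{Lboot}}
At $t=t_0$ the function $\varphi$ is concentrated, with Schwartz tails, within physical distance $\delta^{1/4}\nu^{3/4}$ of the wall point $x_0$. By Lemma \ref{Lwall},
\[
\iint\varphi r\,\Big|_{t=t_0}=r(t_0,x_0,0)+O(\delta^{1/8}).
\]
The number $|r(t_0,x_0,0)|$ is comparable to $|\omega-\Omega|(t_0,x_0,0)$. At $t=0$ we have $|r|\les\delta_1$, by \eqref{r} and \eqref{init}. Integrate \eqref{dual} and use \eqref{main} and \eqref{E}. Since $m$ is nondecreasing, taking suprema gives
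\[
m(t_0)\les\delta_1+\int_0^{t_0}\frac{m(t)}{\sqrt{t_0-t}}\,dt+L\,(m(t_0)+\delta_1)^2 .
\]
The term $Lm(t_0)^2$ is absorbed by \eqref{boot}. The singular Gronwall inequality then gives $m(T_1)\les\delta_1$. The bound on $v^\nu$ was proved in Lemma \ref{Lout}. \qed

\section{Proof of the Theorems}\label{S5}

\subsection{Proof of Theorem \ref{T1}}
At $t=0$ both inequalities in \eqref{boot} are strict. Indeed $m(0)\les\nu^\kappa$. Also, Step 4 of Lemma \ref{Lout} uses only \eqref{H} and the bound $|\omega^\nu-\omega^E|\les z_1$ for $z\ge\nu^{1/3}$, which holds initially by \eqref{I2} and \eqref{W3}. By continuity and Lemma \ref{Lboot}, \eqref{boot} holds with $T_1=T_\nu$. Lemma \ref{Lbulk} now gives
\begin{equation}\label{ode}
\omega=W(t,x,u)+O(\delta_1),\qquad u_y=W(t,x,u)+O(\delta_1)\qquad\text{in }S .
\end{equation}

Let $\varrho=\delta_1^{1/(2M_0+1)}$, and fix $(t,x)$. By \eqref{k2} there is a first height $y_*<R$ at which $u=U-\varrho$. Below it $W(t,x,u)\gtrsim\varrho^{M_0}$, so $y_*\les\varrho^{-M_0}$. Hence \eqref{ode} gives
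\[
\int_0^{u(y)}\frac{d\xi}W=y+O(\delta_1\varrho^{-2M_0})=y+O(\varrho)\qquad\text{for }y\le y_* .
\]
The left side is the height at which $u^P$ takes the value $u(y)$. Since $\Omega$ is bounded, $u=u^P+O(\varrho)$ for $y\le y_*$. Above $y_*$, both $u$ and $u^P$ equal $U+O(\varrho)$, by monotonicity, \eqref{o3} and \eqref{k2}.

In the strip $u^E-U$, $v^\nu$ and $v^E$ are all $O(A)$, so \eqref{C1} holds there. Then \eqref{C2} follows from \eqref{ode} and the H\"older continuity of $W$. For $z\ge z_2$ we have $U-u^P\les\varrho$ and $\Omega\les\varrho^{1/M_0}$, and both estimates follow from \eqref{o2}. \qed

\subsection{Proof of Theorem \ref{T2}}

\subsubsection{Setting up}
Let $\Omega_0(y)$ be smooth, positive and nonincreasing, equal to $1$ on $[0,3]$ and to $e^{-y}$ for large $y$. Let $U=\int\Omega_0$ and $\bu^E=(U,0)$, and let $u^P(t,y)$ be the corresponding solution of the heat equation. As $y\to\infty$ we have $\Omega=e^{t-y}(1+O(e^{-y}))$, with all derivatives. So this is a monotone layer.

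Near the wall it is the Couette flow $z/\eps$, which we perturb with a wavelength slightly shorter than $\eps$. For a small constant $\gamma$, set
\[
H=\nu^{-a},\quad n=\lceil H/\eps\rceil,\quad\vartheta=\gamma H^{-3/2},\quad h=(\vartheta/n)^{1/3},\quad\alpha=\eps hn .
\]
Then $\alpha\les\nu^{1/6}H^{1/6}$, so $\alpha H^{3/2}\to0$. We look for an exact solution of the unforced equations in the form
\[
\bu^c=\big(z/\eps+hu,\ \eps h^2n\,v\big),\qquad (u,v)\ \text{evaluated at }\Big(\frac t{h^2},\ nx,\ \frac z{\eps h}\Big).
\]
From here on, $(t,x,y)$ denote these rescaled variables, and $u,v,\omega$ denote the perturbation. The vorticity of $\bu^c$ is $(1+\omega)/\eps$, where $\omega=u_y-\alpha^2v_x$ solves
\begin{equation}\label{vort}
\omega_t+\vartheta(y\omega_x+\mathcal N)=\omega_{yy}+\alpha^2\omega_{xx},\qquad\mathcal N=(u\omega)_x+(v\omega)_y .
\end{equation}

Write $(u,v)=(\psi_y,-\psi_x)$, let subscripts $k$ denote Fourier modes, and put $\mu_k=\alpha|k|$. As in \cite{Uk}, we use the unknown $b_k=\psi_k'+\mu_k\psi_k$. Then
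\[
\omega_k=b_k'-\mu_kb_k,\qquad\psi_k=\int_0^ye^{-\mu_k(y-y')}b_k\,dy' .
\]
The operator $I_kf=\int_y^\infty e^{-\mu_k(y'-y)}f\,dy'$ inverts $\mu_k-\p_y$. Applying it, we see that \eqref{vort} with the no-slip condition is equivalent to
\begin{equation}\label{b}
\p_tb_k+ik\vartheta yb_k-b_k''+\mu_k^2b_k=F_k:=\vartheta I_k(\mathcal N_k-ikb_k),\qquad b_k|_{y=0}=0 .
\end{equation}
Take $b_{\pm1}(0)=H^{1/2}\chi(y/H)$, where now $0\le\chi\in C_c^\infty(1,2)$ and $\int\chi=1$. All other modes vanish initially. Thus $\omega|_{t=0}=O(H^{-1/2})$.

Let $\|f\|=\|e^{y/H}f\|_{L^2(\R_+)}$. The next lemma is proved in Appendix \ref{B}.

\begin{Lemma}\label{Lan}
If $\gamma$ is small, then for small $\nu$ the problem \eqref{b} has a solution on $0\le t\le1$ with
\[
\sup_t\sum_ke^{|k|}\|b_k\|+\int_0^1\sum_ke^{|k|}\|\omega_k\|\,dt\les H,\qquad\|b_1(t)-b_1(0)\|\les\gamma H .
\]
In particular $|v|\les H^{3/2}$ and $\sup_x\|(u,\alpha v)\|_{L^2_y}\les H$. The constants do not depend on $\gamma$.
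\end{Lemma}

By parabolic regularity for \eqref{b}, $\omega$ is continuous up to the boundary and decays as $y\to\infty$. The vertical velocity of $\bu^c$ is $\eps h^{-1}\vartheta v$. It is bounded by $C\eps/h\les\nu^{1/3}H^{5/6}$, which is $o(\nu^{1/3-a})$.

\subsubsection{The skin friction changes at order one}
Evaluating \eqref{b} on the wall gives
\[
(\omega_1'+\alpha\omega_1)|_{y=0}=i\vartheta\int_0^\infty e^{-\alpha y}b_1\,dy-\vartheta\int_0^\infty e^{-\alpha y}\big(iu\omega+\alpha v\omega\big)_1\,dy .
\]
By Lemma \ref{Lan}, the first term is $i\gamma(1+O(\gamma)+o(1))$. In the second we use the identity
\[
u\omega=\tfrac12\p_y(u^2-\alpha^2v^2)-\alpha^2\p_x(uv).
\]
It shows that this term is $O(\vartheta\alpha H^3)=o(1)$ in $L^1(0,1)$. Next, testing \eqref{vort} with $e^{-y}$ gives
\begin{align*}
\frac d{dt}\int e^{-y}\omega_1={}&-(\omega_1'+\omega_1)|_{y=0}+(1-\alpha^2)\int e^{-y}\omega_1\\
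&-\vartheta\int e^{-y}(iy\omega+iu\omega+v\omega)_1 .
\end{align*}
Both $\vartheta|v|$ and $\vartheta\|u\|_{L^2_y}$ are bounded. Fix $\gamma$ small and integrate over $0\le t\le1$. We obtain $\sup|\omega|>2c_0$, with a constant $c_0>0$ comparable to $\gamma$.

Initially $\omega=o(1)$. So, by the maximum principle, there is a first time $t_*\le1$ at which $|\omega|=2c_0$ at a point of the wall. Let $T_\nu=h^2t_*$.

\subsubsection{Gluing to the Prandtl layer}
We return to physical variables, with $t\le T_\nu$. For $z\ge\eps/4$, the rescaled height $y$ satisfies $y/H\ge2\alpha y\ge H/2$. Lemma \ref{Lan} and the formula for $\psi_k$ show that $\bu^c-(z/\eps,0)$ is $O(\nu^\infty)$ in $L^2$ on this region.

The vorticity perturbation is bounded and vanishes there initially. Interior regularity therefore gives the bound $O(\nu^\infty)$ for all spatial derivatives on $\eps\le z\le2\eps$. The representation \eqref{qhat} gives the same bound for the pressure gradient, and the equation then gives it for the time derivative. Also $u^P(t,y)=y+O(\nu^\infty)$ with all derivatives for $y\le2$ and $t\le h^2$.

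On $\eps\le z\le2\eps$, interpolate with a cutoff between the stream functions, and the pressures, of $\bu^c$ and $(u^P(t,z/\eps),0)$, after matching their additive constants. The resulting field $\bu^\nu$ solves \eqref{NS} with a residual of size $O(\nu^\infty)$ supported in this strip. Let $\bff^\nu$ be its Leray projection.

At $t=0$ we have $\|\bu_0^\nu-\bu^E\|_{L^2}\les\nu^{1/4}$ and $|\eps\omega^\nu_0-\Omega_0|\les\nu^{a/2}\Omega_0$. Moreover
\[
|\nabla^2\bu_0^\nu|\les\eps^{-2}+\eps^{-2}h^{-1}H^{-3/2}\les\nu^{-7/6}.
\]
So the family is $\frac a2$-admissible. Finally $\Omega(T_\nu,0)=1+o(1)$, while $|\eps\omega^\nu-1|=2c_0$ at a wall point at time $T_\nu$. \qed

\appendix

\section{Proof of Lemma \ref{Lker}}\label{A}
Consider the semigroup $e^{t(\p_\xi^2-ik\xi)}$ on $\R_+$ with the Neumann condition. By the Feynman--Kac formula, its kernel is the Neumann heat kernel multiplied by the expectation of $\exp(-ik\int_0^t|\mathsf B|)$ conditioned on the endpoints of $|\mathsf B|$.

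For $k=t=1$, the modulus of this expectation is continuous in the endpoints and less than one. It tends to $e^{-1/12}$ as both endpoints go to infinity. So it is at most $1-c$ whenever the endpoints are at distance at most one. Hence $e^{\p_\xi^2-i\xi}$ has norm less than one on $L^1$. By scaling,
\[
\|e^{t(\p_\xi^2-ik\xi)}\|_{L^1\to L^1}\les e^{-c|k|^{2/3}t}.
\]

The Fourier transform $\hat G(k,\xi)$ in $X$ is the kernel at time one issued from $0$. Using the heat kernel bound on the first and last thirds of the time interval, we get $|\hat G|\les e^{-c|k|^{2/3}}$. The moments of the Brownian bridge give $|\p_k^j\hat G|\le C_je^{-\xi^2/5}$. By interpolation, every $\p_k^j\hat G$ decays rapidly in $(k,\xi)$. So every $\p_X^jG$ decays rapidly in $(X,\xi)$.

The forward Kolmogorov equation and self-similarity give
\[
G_{\xi\xi}+\tfrac12\xi G_\xi=\xi G_X-\tfrac32XG_X-2G,\qquad G_\xi|_{\xi=0}=0 .
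\]
Regard this as an ordinary differential equation in $\xi$, on intervals of length $(1+\xi)^{-1}$. Induction then gives the rapid decay of all the remaining derivatives. \qed

\section{Proof of Lemma \ref{Lan}}\label{B}
From the definitions,
\begin{gather*}
\|I_kf\|\le H\|f\|,\qquad\mu_k\|I_kf\|\le\|f\|,\qquad\|I_k(fg)\|\les H^{1/2}\|f\|_{L^2}\|g\|,\\
H^{-1/2}\|\psi_k\|_{L^\infty}+\|u_k\|_{L^2}+\mu_k\|\psi_k\|_{L^2}\les\|b_k\|,\\
H^{-1/2}\|u_k\|_{L^\infty}+\|u_k'\|_{L^2}+\mu_k\|u_k\|_{L^2}\les\|\omega_k\| .
\end{gather*}
The nonlinearity is $\mathcal N_k=\sum_{j+l=k}[ij\,u_j\omega_l+(v_j\omega_l)'+il\,u_j\omega_l]$. After applying $I_k$, the first two terms have norm $O(H^{1/2}|j|\,\|b_j\|\,\|\omega_l\|)$. For the third we write
\[
u_j\omega_l=(\p_y-\mu_k)(u_jb_l)-u_j'b_l+(\mu_k-\mu_l)u_jb_l .
\]
Since $|\mu_k-\mu_l|\le\mu_j$, it contributes $O(H^{1/2}|l|\,\|b_l\|\,\|\omega_j\|)$. Therefore
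\begin{equation}\label{F}
\|F_k\|\le C_1\vartheta\Big(H|k|\,\|b_k\|+H^{1/2}\sum_{j+l=k}|j|\,\|b_j\|\,\|\omega_l\|\Big).
\end{equation}
The transport term in \eqref{b} is skew-adjoint in the weighted space. Hence
\begin{equation}\label{en}
\tfrac12\tfrac d{dt}\|b_k\|^2+c\|\omega_k\|^2\le C\|b_k\|^2+\|F_k\|\,\|b_k\| .
\end{equation}

We use a radius of analyticity that depends on the solution, following Chemin \cite{Ch}. Let
\[
X=\sum e^{\rho|k|}\|b_k\|,\qquad X_1=\sum|k|e^{\rho|k|}\|b_k\|,\qquad Y=\sum e^{\rho|k|}\|\omega_k\|,
\]
where $\rho(0)=2$ and $\rho'=-2C_1\vartheta(H+H^{1/2}Y)$. As long as $\rho\ge1$, \eqref{F} gives $\sum e^{\rho|k|}\|F_k\|\le\frac12|\rho'|X_1$. Then \eqref{en} gives $X'+\frac12|\rho'|X_1\le CX$. So for $t\le1$,
\[
X+\int\sum e^{\rho|k|}\|F_k\|\,dt\les X(0)\les H .
\]
Integrating \eqref{en} for each $k$ yields
\[
\Big(\int e^{2\rho|k|}\|\omega_k\|^2dt\Big)^{1/2}\les e^{2|k|}\|b_k(0)\|+\int e^{\rho|k|}\|F_k\|\,dt .
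\]
Summing over $k$ gives $\int Y\,dt\les H$. Thus $\rho$ decreases by at most $C\vartheta H^{3/2}=C\gamma$, and stays above $1$ on $[0,1]$ if $\gamma$ is small. These estimates hold uniformly for the truncations to finitely many modes in $x$, and the limit is the required solution.

Finally, \eqref{F} gives $\int_0^1\|F_1\|\,dt\les\gamma H$. The difference $b_1(t)-b_1(0)$ solves \eqref{b} with zero data and an additional source of norm $O((\vartheta H+H^{-2})H)=o(H)$. So \eqref{en} gives $\|b_1(t)-b_1(0)\|\les\gamma H$. \qed

\end{document}
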